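\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\numberwithin{equation}{section}

\renewcommand{\k}{\mathbf{k}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\coh}{\operatorname{coh}}
\newcommand{\ann}{\operatorname{ann}}
\newcommand{\Spec}{\operatorname{Spec}}
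\newcommand{\Fam}{\operatorname{Fam}}
\newcommand{\Conn}{\operatorname{Conn}}
\newcommand{\dv}{\operatorname{\underline{dim}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{A train track model for the families of bricks over a tame algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the one-parameter families of bricks over an arbitrary tame algebra, in characteristic different from $2$, are in bijection with the connected curves carried by finitely many train tracks. The dimension vector of a family is a linear function of the weights of its curve. As an application, we obtain an analogue for tame algebras of Mirzakhani's count of simple closed geodesics: the number of families of bricks of dimension at most $L$ is either bounded or asymptotic to $cL^d$ for an integer $d\geq 2$.
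\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

By Drozd's theorem \cite{Dr1}, a finite dimensional algebra is either tame or wild. In the tame case the indecomposable modules of each dimension fall into finitely many one-parameter families, but the theorem does not say what these families are, or how many there are. For some classes of tame algebras the answer comes from surfaces. Baur and Coelho Sim\~oes \cite{BS} described the modules over gentle algebras by curves. He, Zhou and Zhu \cite{HZZ} gave a model for skew-gentle algebras by tagged curves, with an intersection-dimension formula and a classification of support $\tau$-tilting modules.

The one-parameter families which are visible in $\tau$-tilting theory \cite{AIR} are the families of \emph{bricks}, that is, of modules with only scalar endomorphisms. For gentle algebras from triangulated surfaces they correspond to simple closed curves, by Gei{\ss}, Labardini-Fragoso and Schr\"oer \cite{GLS}. Gei{\ss} \cite{G} treated skew-gentle algebras, and \cite{DLPPRT} relates the families over certain gentle algebras to interval exchanges. On the geometric side, Mirzakhani \cite{Mi} proved that the number of simple closed geodesics of length at most $L$ on a hyperbolic surface is asymptotic to a constant times an integer power of $L$.

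The algebraic results just mentioned start from a list of the indecomposable modules. There is no such list for a general tame algebra, and what is known in that generality is qualitative. The families of bricks correspond to the generic bricks \cite{CB2,BPS}, these are the generic $\tau^-$-rigid modules \cite{Sc}, and the $g$-vector fan is dense \cite{PY}; see \cite{MP} for a survey. The aim of this paper is to describe and to count the families of bricks over every tame algebra.

We write $\Fam(A)$ for the set of one-parameter families of bricks over $A$ (see Definition~\ref{def:fam}). For a train track $\Theta$, we write $\Conn(\Theta)$ for the set of positive integral weights whose multicurve is connected (see Definition~\ref{def:track}). Our first result is the following.

\begin{thmx}[Theorem~\ref{thm:model}]\label{thm:A}
Let $A$ be a tame algebra. There are finitely many train tracks $\Theta_1,\dots,\Theta_N$ and a bijection
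$$\begin{array}{ccc}
\bigsqcup_{j=1}^N\Conn(\Theta_j)&\to&\Fam(A)\\
w&\mapsto&B(w)
\end{array}$$
such that the following hold on each $\Theta_j$.
\begin{enumerate}
\item The annihilator of $B(w)$ is an ideal $I_j$ which does not depend on $w$.
\item The dimension vector of $B(w)$ is given by a linear function of $w$ which vanishes at no nonzero weight.
\item The $g$-vector of $B(w)$ over $A/I_j$ is given by a linear function of $w$.
\end{enumerate}
\end{thmx}

As an application, we determine the growth of the number of families.

\begin{thmx}[Theorem~\ref{thm:count}]\label{thm:B}
Let $A$ be a tame algebra with $n$ simple modules, and suppose that $\Fam(A)$ is infinite. There is an integer $d$ with $2\leq d\leq n-1$ such that, for every norm on $\RR^n$, the limit
$$\lim_{L\to\infty}\ \frac{|\{B\in\Fam(A)\mid \|\dv B\|\leq L\}|}{L^d}$$
exists and is a positive real number.
\end{thmx}

In the language of \cite{BPS}, the number of generic bricks of endolength at most $L$ is bounded or asymptotic to $cL^d$. Thus linear growth, fractional exponents and logarithmic factors never occur. Freedom in the norm means that the rescaled dimension vectors can be counted in any centrally symmetric convex body. The value $d=n-1$ is attained for every $n\geq3$. Both theorems concern families only; we do not count isolated bricks or $\tau$-rigid modules.

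The proof builds a noncommutative projective curve from a single family of bricks, in the spirit of the constructions for hereditary algebras in \cite{BGL,CB3}. Tameness makes this curve nodal, by a theorem of Drozd \cite{Dr2}. Its possible types match those in the work of Drozd--Voloshyn \cite{DV} and Burban--Drozd \cite{BD3}. We treat its perfect complexes by the method of triples \cite{BD2} and by gluing along a graph, as in \cite{HKK}. This leads to a skew-gentle quiver, and then to a train track. The dynamical input is the equidistribution theorem of Delecroix, Goujard, Zograf and Zorich \cite{DGZZ}, together with a result of Boissy and Lanneau \cite{BL}.

The paper is organized as follows. In \S1 we define families of bricks and reduce to faithful ones. In \S2 we count the connected curves carried by an arbitrary train track. In \S3 we construct the curve of a faithful family and find its type. In \S4 we describe objects on this curve by multicurves and prove a dimension formula. In \S5 we prove the main theorems. In \S6 we work out an example.

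Throughout, $\k$ is an algebraically closed field of characteristic different from $2$, and modules are left modules. We put $D=\Hom_\k(-,\k)$ and $\hom=\dim_\k\Hom$. ``Almost all'' means all but finitely many, and ``general'' means in a dense Zariski open set. We write $\per$ for categories of perfect complexes. Derived categories carry their usual dg enhancements, and their limits are homotopy limits.

\section{Families of bricks}

\subsection{One-parameter families}

Let $A$ be a finite dimensional tame algebra. A \emph{parametrization} is an $A$-$R$-bimodule $M$, where $R=\k[t,h^{-1}]$ for a nonzero polynomial $h$, with two properties. First, $M$ is free of finite positive rank over $R$. Second, on finite dimensional modules the functor $M\otimes_R-$ preserves indecomposability, non-isomorphism and Auslander--Reiten sequences. For $h(\lambda)\neq0$ put $M_\lambda[j]=M/M(t-\lambda)^j$ and $M_\lambda=M_\lambda[1]$. Then $\tau M_\lambda\cong M_\lambda$.

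\begin{theorem}[\cite{CB2}]\label{thm:CB}
For each $r$ there are finitely many parametrizations $M$ such that almost every indecomposable $A$-module of dimension $r$ has the form $M_\lambda[j]$ for one of them.
\end{theorem}

\begin{definition}\label{def:fam}
A \emph{family of bricks} is a parametrization $B$ such that $B_\lambda$ is a brick for infinitely many $\lambda$, hence for almost all $\lambda$. Two families are identified if they have infinitely many members in common. We denote by $\Fam(A)$ the set of families of bricks, and put $\dv B=\dv B_\lambda$.
\end{definition}

The condition $B_\lambda\cong B'_\mu$ is constructible, so two identified families have almost all of their members in common. Since $M_\lambda[j]$ is not a brick for $j\geq2$, almost all bricks of a given dimension belong to finitely many families of bricks.

The annihilator $\ann B$ consists of the elements which kill infinitely many $B_\lambda$, or equivalently all of them. We call $B$ \emph{faithful} if $\ann B=0$. Quotients of $A$ are tame, and the families with annihilator $I$ are the faithful families over $A/I$.

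\subsection{$g$-vectors and annihilators}

Let $B\in\Fam(A)$. For almost all $\lambda$, the minimal projective presentations $P_1\to P_0$ of the $B_\lambda$ have the same terms. The class $g=[P_0]-[P_1]$ is the \emph{$g$-vector} of $B$. We regard it as a linear form on dimension vectors. The Auslander--Reiten formula (see \cite[Proposition~2.4]{AIR}) gives
\begin{equation}\label{eq:g}
g(L)=\hom(P_0,L)-\hom(P_1,L)=\hom(B_\lambda,L)-\hom(L,B_\lambda).
\end{equation}
Part (2) of the next lemma is a case of Fei's formula for tropical $F$-polynomials \cite{F}.

\begin{lemma}\label{lem:g}
Let $B\in\Fam(A)$ have $g$-vector $g$.
\begin{enumerate}
\item $\Hom(B_\lambda,B_\mu)=0$ for general $(\lambda,\mu)$.
\item For each finite dimensional module $N$ and almost all $\lambda$, we have $\hom(B_\lambda,N)=\max_{L\subseteq N}g(L)$.
\item $B$ is determined by $g$.
\item The ideal $\ann B$ depends only on the signs at $g$ of finitely many integral linear forms, which do not depend on $B$. In particular only finitely many annihilators occur.
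\end{enumerate}
\end{lemma}

\begin{proof}
(1) Otherwise the spaces $\Hom(B_\lambda,B_\mu)$ form a line bundle near a point of the diagonal. A local section through the identity consists of isomorphisms near that point, which is impossible.

(2) The inequality $\geq$ follows from \eqref{eq:g}. For a cofinite set $U$ of parameters, let $L_U$ be the largest submodule of $N$ in the torsion class generated by the $B_\mu$ with $\mu\in U$. Choose $U$ with $L=L_U$ minimal. By (1), for almost all $\lambda\in U$ the set $U'=\{\mu\in U\mid\Hom(B_\mu,B_\lambda)=0\}$ is cofinite. Then $L=L_{U'}$, so $\Hom(L,B_\lambda)=0$. Also $\Hom(B_\lambda,N/L)=0$. Hence $\hom(B_\lambda,N)=\hom(B_\lambda,L)=g(L)$.

(3) Applying (2) to the simple modules shows that $g$ determines $P_0$, hence $P_1$. The orbit of a minimal presentation of $B_\lambda$ in $\Hom(P_1,P_0)$ has codimension $\hom(B_\lambda,\tau B_\lambda)=1$; see \cite[\S3]{DF}. The union of these infinitely many orbits is constructible, so it contains a dense open set. Two families with the same $g$-vector therefore share infinitely many members.

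(4) For $a\in A$ we have $\Hom(X,D(A/aA))=D(X/aX)$. So $aX=0$ if and only if $\hom(X,D(A/aA))=\hom(X,DA)$. By (2), for $X=B_\lambda$ this depends only on the signs of $g(u-v)$, where $u,v$ are dimension vectors bounded by $\dv DA$.
\end{proof}

The next observation is well known; cf.\ \cite{MP}.

\begin{lemma}\label{lem:pd}
If $B$ is faithful, then almost all $B_\lambda$ have projective dimension at most one and satisfy $\Hom(B_\lambda,A)=0$.
\end{lemma}

\begin{proof}
For almost all $\lambda$, Lemma~\ref{lem:g}(1) gives a faithful finite direct sum $Y$ of modules $B_\mu$ with $\Hom(Y,B_\lambda)=0=\Hom(B_\lambda,Y)$. This sum cogenerates $A$ and generates $DA$. So $\Hom(B_\lambda,A)=0$ and $\Hom(DA,\tau B_\lambda)=0$, and the second equality bounds the projective dimension by one.
\end{proof}

\section{Connected curves on train tracks}

\subsection{Weights and splitting}

\begin{definition}\label{def:track}
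A \emph{train track} $\Theta$ consists of finitely many \emph{switches} and \emph{branches}. Each branch has two \emph{ends}. Each switch has two \emph{sides}, each of which is a nonempty linearly ordered set of ends, and every end lies on exactly one side. We read a side from left to right, looking out of the switch.

Let $W(\Theta)$ be the space of real functions on the branches for which the two sides of each switch have the same sum. A \emph{weight} is a nonnegative element of $W(\Theta)$.

For an integral weight $w$, replace each branch $b$ by $w(b)$ parallel strands. Along a branch and across a switch, join the $i$-th strand from the left to the $i$-th strand from the right as seen from the other direction. This gives a multicurve $\gamma(w)$. We call $w$ \emph{connected} if $\gamma(w)$ has one component, and denote by $\Conn(\Theta)$ the set of connected positive integral weights.
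\end{definition}

For a positive weight $w$, represent each switch by an interval and each branch $b$ by a foliated rectangle of width $w(b)$. The same gluing rule gives an oriented foliated surface $N(\Theta,w)$.

A \emph{cusp} is a pair of consecutive ends on a side. It marks a point of the switch interval, from which a \emph{singular leaf} leaves through the opposite side. If this leaf runs into another cusp, it is called a \emph{connection}. Its \emph{length} is the number of branches it traverses, and may be zero.

\begin{lemma}\label{lem:split}
Let $\Theta$ be a train track and $m\geq1$. There are finitely many train tracks $\Theta_j$ and injective linear maps $\iota_j:W(\Theta_j)\to W(\Theta)$ with the following properties.
\begin{enumerate}
\item Every nonzero weight on $\Theta$ is $\iota_j(w)$ for a unique $j$ and a unique positive weight $w$. It is integral if and only if $w$ is.
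\item For every integral weight $w$ on $\Theta_j$, the multicurves $\gamma(w)$ and $\gamma(\iota_jw)$ are identified. The number of occurrences in $\gamma(\iota_jw)$ of a given path of at most $m$ branches is a linear function of $w$.
\item Let $w$ and $\iota_jw$ be positive. If $\iota_jw$ has a connection of length less than $m$, then $\Theta_j$ has fewer cusps than $\Theta$. Otherwise the numbers of cusps agree and $\iota_j$ is bijective.
\end{enumerate}
\end{lemma}

\begin{proof}
After deleting the branches of weight zero, we may consider a positive weight. The cusps on the two sides cut each switch interval into subintervals. Define a track $\Theta'$ whose switches are the branches of $\Theta$ and whose branches are these subintervals. The two sides of a switch $b$ list the subintervals lying in the two ends of $b$. The lengths of the subintervals form a positive weight on $\Theta'$.

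Only finitely many patterns of subintervals occur. For each pattern, summation is a bijection from the positive weights on $\Theta'$ to the weights on $\Theta$ with that pattern. The inverse is given by differences of partial sums, so integrality is preserved in both directions. The multicurves are the same. A path of $l+1$ branches in $\Theta$ either does not occur or becomes a path of $l$ branches in $\Theta'$.

Passing to $\Theta'$ moves each cusp half a branch along its singular leaf. So a connection of length $l\geq1$ becomes one of length $l-1$, and the two cusps of a connection of length zero disappear. If there is no connection of length zero, the pattern is stable under small changes of the weight. The lemma follows by performing this step $m$ times.
\end{proof}

\subsection{Connections}

\begin{lemma}\label{lem:short}
Let $\Theta$ be a connected track with $s$ switches. For Lebesgue almost every positive weight, all connections have length less than $2s$.
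\end{lemma}

\begin{proof}
Let $o(\Theta)$ be the number of components of $\Theta$ on which the foliation is orientable. The linear relations among the switch equations come from the orientations of these components. Hence
$$\dim W(\Theta)=|\text{branches}|-|\text{switches}|+o(\Theta).$$
Cutting along a connection $\alpha$ of length $l$ gives a track $\Theta_\alpha$ with $l$ more branches and $l+1$ more switches. The weights having a connection of this combinatorial type lie in a linear image of $W(\Theta_\alpha)$. There are countably many types. So, outside a null set of weights, every connection satisfies $o(\Theta_\alpha)>o(\Theta)$.

In that case the cut surface has a component $N_1$ whose foliation has a transverse orientation pointing outwards along each copy of $\alpha$ in $N_1$. This is clear if $\alpha$ separates. If $\alpha$ does not separate, then $\Theta_\alpha$ is orientable and $\Theta$ is not. So the transverse orientations on the two copies do not match, and we may take both to point outwards.

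A segment of a switch interval between two consecutive points of $\alpha$ cannot lie in $N_1$, since its orientation would point outwards at both ends. But $N_1$ borders $\alpha$ on at least one side. Hence $\alpha$ meets each switch interval at most twice, and $l+1\leq2s$.
\end{proof}

\subsection{The counting theorem}

A track with one switch is the same thing as a permutation or a generalized permutation. A positive weight on it is an interval exchange or a linear involution. Such a track is \emph{irreducible} if it is a cross section of the vertical foliation of an abelian or quadratic differential; see \cite{BL}. We use the following two results.

\begin{theorem}[{\cite[Theorem~C]{BL}}]\label{thm:BL}
If a linear involution has no connection, then its generalized permutation becomes irreducible after finitely many steps of Rauzy--Veech induction.
\end{theorem}

An interval exchange without connections is already irreducible.

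\begin{theorem}[{\cite[Theorems~1.2 and 1.4, \S2]{DGZZ}}]\label{thm:DGZZ}
Let $\Theta$ be an irreducible track with one switch. There is a constant $P_1>0$ with the following property. For every open box $V$ relatively compact in the cone of positive weights, the proportion of integral weights in $LV$ whose closed leaves form a single band of parallel leaves tends to $P_1$ as $L\to\infty$.
\end{theorem}

Here $P_1$ is the relative contribution of one-cylinder square-tiled surfaces to the Masur--Veech volume of a component of a stratum. It is positive because every component contains a one-cylinder surface \cite{Z2}. The lattice in \cite{DGZZ} is that of half-integers in the quadratic case, which only changes the scale.

\begin{lemma}\label{lem:density}
Let $\Theta$ be a connected track with at least one cusp, and let $w_0$ be a positive weight without connections. Then $d=\dim W(\Theta)\geq2$. Moreover, there are a neighborhood $V$ of $w_0$ and $p>0$ such that, for each box $V'\subseteq V$, the proportion of connected weights among the integral weights in $LV'$ tends to $p$.
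\end{lemma}

\begin{proof}
For a multiple of an integral weight, every singular leaf is a connection. So $d\geq2$.

There is no closed leaf, since the frontier of a maximal annulus of closed leaves would contain a connection. By Keane's classical argument (\cite{Ke}, \cite[Expos\'e~9]{FLP}), every infinite half-leaf is dense. Fix a switch, and cut along each singular leaf until it first meets this switch. The result is a track with one switch, and a weight on it without connections. By Theorem~\ref{thm:BL}, finitely many further steps make this track irreducible.

Near $w_0$, all these steps are invertible linear changes of coordinates which preserve the integral weights and the number of components of their multicurves. So we may assume that $\Theta$ is irreducible with one switch.

An integral weight has a single band if and only if it equals $hw$, with $h\geq1$ an integer and $w$ connected. This expression is unique. If $f(L)$ counts the single-band weights in $LV'$, then the number of connected weights in $LV'$ is $\sum_h\mu(h)f(L/h)$, where $\mu$ is the M\"obius function. Since $f(L)\leq CL^d$ for all $L>0$ and $d\geq2$, Theorem~\ref{thm:DGZZ} and dominated convergence give the claim with $p=P_1/\zeta(d)$.
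\end{proof}

\begin{proposition}\label{prop:count}
Let $\Theta$ be any train track. Let $\ell$ be a seminorm on $W(\Theta)$ which is positive on nonzero weights. Either $\Conn(\Theta)$ is finite, or
$$|\{w\in\Conn(\Theta)\mid\ell(w)\leq L\}|\sim cL^d$$
for some $c>0$ and an integer $d\geq2$ independent of $\ell$. In the second case, $\Conn(\Theta)$ has positive density in every box of some open subset of a rational subspace of dimension $d$.
\end{proposition}

\begin{proof}
We use induction on the number of cusps. If $\Theta$ is disconnected, then $\Conn(\Theta)$ is empty. If $\Theta$ is connected and has no cusp, it is a circle, and $\Conn(\Theta)$ has one element.

Otherwise apply Lemma~\ref{lem:split} with $m=2s$, where $s$ is the number of switches, and retain the $\Theta_j$ which account for the positive weights on $\Theta$. Induction applies to those with fewer cusps. The others account for a finite union $U$ of open polyhedral cones in $W(\Theta)$, on which there is no connection of length less than $2s$.

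Suppose that $U\neq\emptyset$, and put $d=\dim W(\Theta)$. By Lemma~\ref{lem:short}, almost every point of $U$ has no connection at all. By Lemma~\ref{lem:density}, $d\geq2$ and the local density $p>0$ is defined on an open subset of full measure in $U$.

The set $U_1=\{w\in U\mid\ell(w)\leq1\}$ is bounded and Jordan measurable. Given $\varepsilon>0$, fill it up to volume $\varepsilon$ by finitely many disjoint boxes on which $p$ is constant. The dilation by $L$ of the remainder contains at most $(\varepsilon+o(1))L^d$ lattice points, with volume normalized by the lattice. Hence the number of connected weights in $LU_1$ is asymptotic to $L^d\int_{U_1}p$. Adding the finitely many contributions finishes the proof.
\end{proof}

\section{The noncommutative curve of a faithful family}\label{sec:curve}

In this section and the next, $A$ is a tame algebra which has a faithful family of bricks.

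\subsection{Construction of the curve}

Let $M$ be a faithful family of bricks, of rank $r$ over $R$. Choose a general parameter $o$, which we take to be $t=0$, and put $B=M_o$. Thus $B$ is a brick, Lemma~\ref{lem:pd} holds for it, and $\Hom(B,M_\lambda)=0=\Hom(M_\lambda,B)$ for almost all $\lambda$. Put
$$K=\k(t),\qquad O=\k[t]_{(t)},\qquad S=\End_K(M\otimes_RK),\qquad S_o=\End_O(M\otimes_RO).$$
We have $A\subseteq S_o\subseteq S\cong\mathrm{Mat}_r(K)$.

Let $f:P_1\to P_0$ be the minimal presentation of $B$, and let $A\to\Lambda$ be the universal localization at $f$. It is a ring epimorphism, and $\Lambda$ is a finitely generated $\k$-algebra. The $\Lambda$-modules are the $A$-modules in
$$B^\perp=\{X\mid\Hom(B,X)=0=\Ext^1(B,X)\}.$$

\begin{lemma}\label{lem:loc}
The algebra $\Lambda$ embeds in $S$ over $A$, and we have $\Lambda\cap S_o=A$ and $\Lambda+S_o=S$.
\end{lemma}

\begin{proof}
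Since $B$ has projective dimension one, $D\Ext^1(B,X)\cong\Hom(X,\tau B)=\Hom(X,B)$ for all modules $X$.

The map $\Hom(f,M\otimes O)$ is a map of free $O$-modules which is invertible over $K$. Its reduction modulo $t$ has a one-dimensional kernel. So does its reduction modulo $t^2$, because $M_o[2]$ is a nonsplit extension of $B$ by $B$. Therefore $M\otimes K\in B^\perp$ and $\Ext^1(B,M\otimes O)\cong\k$. We obtain a ring homomorphism $\Lambda\to S$, and $\Ext^1(B,S_o)$ has dimension $r$.

Starting with $A_0=A$, form universal extensions $0\to A_j\to A_{j+1}\to B^{r_j}\to0$. As $B$ is a brick and $\Hom(B,A)=0$, the union of the $A_j$ lies in $B^\perp$. It is the reflection of $A$ into $B^\perp$, so it equals $\Lambda$.

Consider the induced map $\varphi:\Lambda/A\to S/S_o$. Both modules are directed unions of modules finitely filtered by $B$. Both are killed by $\Ext^1(B,-)$, being quotients of modules in $B^\perp$. The connecting homomorphisms identify $\Hom(B,\varphi)$ with
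$$\Ext^1(B,A)\to\Ext^1(B,S_o).$$
Both spaces have dimension $r$. The dual map $\Hom_A(S_o,B)\to\Hom_A(A,B)$ is surjective, because $B$ is an $S_o$-module. So $\Hom(B,\varphi)$ is bijective.

It follows that $\Hom(X,\varphi)$ is bijective for $X$ finitely filtered by $B$, and then for directed unions of such modules. Hence $\varphi$ is an isomorphism, which is the assertion.
\end{proof}

\begin{proposition}\label{prop:curve}
There are an integral projective curve $C$ with normalization $\PP^1$ and a coherent sheaf of orders $\cA\subseteq S$ on $C$ such that $\cA\otimes^L_A-:\per A\to\per\cA$ is an equivalence. The point $o$ is a smooth point of $C$, the stalk of $\cA$ at $o$ is $S_o$, and $\cA(C\setminus\{o\})=\Lambda$.
\end{proposition}

\begin{proof}
The $K$-space $S/K\Lambda$ is a quotient of $S_o$, so it is finitely generated over $O$ and hence zero. Thus $\Lambda$ is prime. It is finitely generated, infinite dimensional and contained in $\mathrm{Mat}_r(K)$, so it has Gelfand--Kirillov dimension one. By the theorem of Small and Warfield \cite{SW}, such an algebra is a finite module over its center. The center $Z=\Lambda\cap K$ is then an affine domain of dimension one.

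We claim that $K$ is the fraction field of $Z$. For general $z\in\Spec Z$ we have $\Lambda/\mathfrak m_z\Lambda\cong\mathrm{Mat}_r(\k)$. If $K$ were larger than the fraction field, the fiber over $z$ of the rational map from the $t$-line would contain a subscheme of length two. Then either $M_\lambda\oplus M_\mu$ with $\lambda\neq\mu$, or $M_\lambda[2]$, would be a module over $\mathrm{Mat}_r(\k)$. It would be isomorphic to $M_\lambda\oplus M_\lambda$, a contradiction.

The normalization of $Z$ is therefore the ring of functions on $\PP^1\setminus F$, for a nonempty finite set $F$, and $Z$ has finite codimension in it. Now $Z\cap O\subseteq A$ is finite dimensional, which forces $F=\{o\}$. Let $C=\Spec Z\cup\{o\}$, and let $\cA$ be the sheaf defined by $\Lambda$ and $S_o$. Its cohomology is that of the complex $\Lambda\oplus S_o\to S$. By Lemma~\ref{lem:loc}, $H^0(\cA)=A$ and $H^1(\cA)=0$. So the functor is fully faithful.

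Its image is a thick subcategory containing $\cA$. It also contains the nonzero object $\cA\otimes^L_AB$, which is supported at $o$. As $S_o\cong\mathrm{Mat}_r(O)$, this object generates all perfect complexes supported at $o$. So the image contains all twists $\cA(jo)$, $j\in\ZZ$. These generate $\per\cA$, because the divisor $o$ is ample.
\end{proof}

\subsection{Nodality}

We use the following theorem of Drozd.

\begin{theorem}[\cite{Dr2}; see also \cite{BD1}]\label{thm:nodal}
Let $\Gamma$ be an order over the completed local ring of a point on a reduced curve over $\k$. If the category of finite length $\Gamma$-modules is not wild, then $\Gamma$ is \emph{nodal}. This means that $H=\End_\Gamma(\operatorname{rad}\Gamma)$ is hereditary, $\operatorname{rad}H=\operatorname{rad}\Gamma$, and $H\otimes_\Gamma U$ has length at most two over $\Gamma$ for each simple module $U$.
\end{theorem}

The finite length modules over a completion of $\Lambda$ form a full exact subcategory of the category of $A$-modules. Since $A$ is not wild, all completions of $\cA$ are nodal.

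Choose a finite set of points of $C$ outside which $C$ is smooth and $\cA$ is a maximal order. Let $J\subseteq\cA$ be the radical at these points, and the unit ideal elsewhere. The ring of multipliers $\cH$ of $J$ is a hereditary order on $\PP^1$ in which $J$ is again an ideal. Hence $\coh\cH\simeq\coh\XX$ for a weighted projective line $\XX$ \cite[Appendix~A]{RV}. The weight $w_p$ of a point $p\in\PP^1$ is the number of simple $\cH$-modules at $p$.

We call the simple $\cH/J$-modules \emph{marks}. By the length condition in Theorem~\ref{thm:nodal}, each mark is of one of three kinds.
\begin{itemize}
\item A \emph{plain} mark restricts to a simple $\cA/J$-module which occurs in no other mark.
\item A \emph{glued} mark restricts to a simple module which is also the restriction of exactly one other mark, and occurs nowhere else.
\item A \emph{split} mark restricts to the sum of two distinct simple modules which occur in no other mark.
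\end{itemize}

The following is the description by triples of \cite{BD2}.

\begin{lemma}\label{lem:triple}
The natural functor $\per\cA\to\per\cH\times_{\per\cH/J}\per\cA/J$ is an equivalence.
\end{lemma}

\begin{proof}
It is fully faithful because $0\to\cA\to\cH\oplus\cA/J\to\cH/J\to0$ is exact.

Take an object $(E,V)$ of the fiber product, and let $X$ be the homotopy fiber of $E\oplus V\to\cH/J\otimes^LE$. We must check that $X$ is perfect and has image $(E,V)$. This can be done after completion at each of the chosen points. There $E$ is a bounded complex $P^\bullet$ of projectives with $dP^i\subseteq JP^{i+1}$, and $V$ has zero differential. So $X$ is the subcomplex of $P^\bullet$ consisting of the elements whose reduction lies in $V$. Its terms are projective over $\cA$, and it induces $P^\bullet$ and $V$.
\end{proof}

\subsection{The three types}

Call $p\in\PP^1$ \emph{active} if some mark at $p$ is not plain. The next list should be compared with the tame nodal curves of \cite{DV,BD3}.

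\begin{proposition}\label{prop:types}
One of the following holds.
\begin{enumerate}
\item[(I)] No point is active, and $\XX$ is domestic or tubular.
\item[(II)] There are two points outside which no point is active or has weight greater than one.
\item[(III)] Exactly one point is active. Exactly two other points have weight greater than one, and both have weight two.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $E$ be a locally projective $\cA$-module. For large $j$, the twist $E(jo)$ corresponds to an $A$-module $X\in\per A$. We have $\Ext^i(X,A)=0$ for $i\geq2$, so $X$ has projective dimension at most one. The variety of modules of dimension $e=\dim X$ is therefore smooth at $X$, of dimension $e^2-\chi(X,X)$, where $\chi$ is the Euler form. For a tame algebra this variety has dimension at most $e^2$ \cite{P}. Hence $\chi(E,E)\geq0$.

Let $\wt E=\cH\otimes E$ have rank $\rho$ on $\XX$, and let $m_i$ be the multiplicity of the mark $i$ in $\wt E/J\wt E$. The $m_i$ at each point add up to $\rho$. Glued marks have equal multiplicities, and $m_i=m_i^++m_i^-$ at a split mark. By Lemma~\ref{lem:triple}, all nonnegative integers subject to these conditions occur.

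The endomorphism sheaf of $\wt E$ has colength $\frac12(\rho^2-\sum_{i\text{ at }p}m_i^2)$ at $p$ in the endomorphism sheaf of a bundle of rank $\rho$ on $\PP^1$. Passing from $\wt E$ to $E$ changes $\chi$ by $-m_i^2$ for each glued pair and by $-2m_i^+m_i^-$ for each split mark. Take $m_i^+=m_i^-$ and rescale to $\rho=1$. Then $\chi(E,E)\geq0$ reads
\begin{equation}\label{eq:chi}
\sum_p\Big(1-\sum_{i\text{ plain at }p}m_i^2\Big)\leq2.
\end{equation}
This holds for all nonnegative rational solutions of the conditions. An inactive point can be made to contribute $1-1/w_p$.

Form a graph on the active points, with an edge for each glued pair and a half-edge for each other mark. Fix a connected component with $v$ vertices. We show that it can be made to contribute $1$ if $v=1$, to contribute $2$ if $v=2$, and more than $2$ if $v\geq3$. For $v=1$ put all the mass on a loop or a split mark. For $v=2$ put it on an edge joining the two vertices.

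Let $v\geq3$. The solutions on the component form a polytope, and $\cA$ itself gives a point of it with all coordinates positive. Let $u_p$ be the total mass on the plain marks at $p$. The contribution is at least $F=\sum_p(1-u_p^2)$.

At an extreme point of the polytope, each component of the support has at most as many edges and half-edges as vertices. If one of its vertices meets only one of them, and this is not a loop, then it has mass one and is the whole component. Otherwise a count of incidences shows that the component has no half-edge. So all $u_p$ lie in $\{0,1\}$.

Choose two edges which are not loops and have different pairs of endpoints. For each, choose an extreme point where it has positive mass. There $u$ vanishes at its endpoints, so $F\geq2$. If $F=2$ at both extreme points, then their vectors $u$ differ, and $F>2$ at the midpoint by strict concavity.

Thus \eqref{eq:chi} allows at most two active points, and it bounds $\sum(1-1/w_p)$ over the inactive points by two minus their number. This gives the three cases.
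\end{proof}

\section{Objects via multicurves}\label{sec:objects}

In this section we assume that we are in case (II) or (III) of Proposition~\ref{prop:types}.

\subsection{A skew-gentle quiver}

In case (II), let $a,b\geq1$ be the weights of the two points. On $\XX$ there is the canonical tilting bundle \cite{GL} given by the two chains
$$\cO\to\cO(\vec x_1)\to\dots\to\cO(a\vec x_1),\qquad\cO\to\cO(\vec x_2)\to\dots\to\cO(b\vec x_2)=\cO(a\vec x_1).$$
It identifies $\per\cH$ with the derived category of a quiver of type $\wt A_{a,b}$. The cokernels of the $a+b$ maps are the simple sheaves at the two points. By Serre duality, the derived fibers at these simple sheaves are, up to shifts, the cones of the $a+b$ arrows.

In case (III), let $a$ be the weight of the active point. Then $\XX$ is the quotient of the line with weights $(a,a)$ by an involution exchanging the two chains. Inducing the above tilting bundle identifies $\per\cH$ with the derived category of diagrams
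$$X_0^+\oplus X_0^-\to X_1\to\dots\to X_{a-1}\to X_a^+\oplus X_a^-.$$
The derived fibers at the marks of the active point are, up to shifts, the cones of these $a$ maps.

Plain marks impose no condition in Lemma~\ref{lem:triple}. So in both cases $\per A$ is the limit of a diagram indexed by a finite trivalent graph with legs, as follows.

There is a vertex $v$ for each of the maps above. It carries the category $D^b(\k A_2)$. Its three flags carry the functors source, target and cone to $D^b(\k)$, with suitable shifts. An \emph{inner edge} identifies two such complexes; it comes from a term common to two maps or from a glued pair. A \emph{split leg} decomposes one complex into two summands; it comes from a split mark or from an end of the diagram in case (III). The remaining flags are \emph{free legs}.

An object $X$ thus consists of objects $X_v$ for the vertices, complexes $X_e$ for the edges and legs, and an isomorphism for each flag. The complex $\RHom(Y,X)$ is the homotopy fiber of
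\begin{equation}\label{eq:d}
\partial:\bigoplus_v\RHom(Y_v,X_v)\oplus\bigoplus_e\RHom_e(Y_e,X_e)\to\bigoplus_{\text{flags }(v,e)}\RHom(Y_e,X_e),
\end{equation}
where $\RHom_e$ respects the decomposition if $e$ is a split leg.

Taking the long exact cohomology sequence is an equivalence from $D^b(\k A_2)$ to the category of bounded exact sequences of finite dimensional vector spaces. Indeed, in both categories the indecomposables form a chain indexed by $\ZZ$. Apart from scalars, the only maps go from each one to the next, and the functor preserves them.

\begin{construction}\label{cons:Q}
Let $Q$ be the quiver with vertices $(e,i)$, where $e$ is an edge or a leg and $i\in\ZZ$. For each $v$ it has a bi-infinite \emph{line} of arrows, following the long exact sequence of $X_v$. Vertices over split legs are called \emph{special}.

Let $\cT$ be the category of finite dimensional representations of $Q$ which are exact along each line and have a decomposition $V^+\oplus V^-$ at each special vertex. Cohomology gives a functor
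$$\Phi:\per A\to\cT.$$
The \emph{rank vector} of an object of $\cT$ lists the ranks of the arrows and the dimensions of the spaces $V^\pm$.
\end{construction}

If we record each decomposition by an idempotent loop, $Q$ with the zero relations along the lines becomes an infinite skew-gentle quiver, in the sense of \cite{GP,HZZ}.

\begin{proposition}\label{prop:Phi}
The functor $\Phi$ is full and essentially surjective, and it reflects isomorphisms. There is a bilinear form $\beta$ in the rank vectors such that, for all $X,Y\in\per A$,
\begin{equation}\label{eq:hom}
\hom(Y,X)=\hom(\Phi Y,\Phi X)+\varepsilon(Y,X),
\end{equation}
where $\varepsilon(Y,X)=\hom(\Phi(Y[1]),\Phi X)+\beta(Y,X)\geq0$.
\end{proposition}

\begin{proof}
Essential surjectivity and the reflection of isomorphisms follow from the description of the objects. Let $\partial^i$ be the map induced by \eqref{eq:d} in degree $i$. Then $\ker\partial^i=\Hom(\Phi(Y[-i]),\Phi X)$, and there is an exact sequence
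$$0\to\operatorname{coker}\partial^{-1}\to\Hom(Y,X)\to\ker\partial^0\to0.$$
So $\Phi$ is full, and \eqref{eq:hom} holds with $\varepsilon=\dim\operatorname{coker}\partial^{-1}$. Here $\beta$ is the dimension of the target of $\partial^{-1}$ minus that of its source. Both are bilinear in the rank vectors.
\end{proof}

In particular $\Phi$ induces a bijection on isomorphism classes.

\subsection{Walks and crossings}\label{subsec:walks}

Let $\wt Q$ consist of two copies of $Q$ identified at the special vertices, and let $\sigma$ exchange the copies. Since $\operatorname{char}\k\neq2$, the category $\cT$ is that of $\sigma$-equivariant exact representations of $\wt Q$. Each vertex of $\wt Q$ lies on two lines, except for those over free legs, and the zero relations along the lines make $\wt Q$ gentle.

A \emph{walk} in $\wt Q$ traverses arrows in either direction and changes lines at every intermediate vertex. Its visits to vertices are its \emph{positions}. A walk $\gamma$ with a local system $\mathcal L$ defines a representation $M(\gamma,\mathcal L)$.

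Every finite dimensional indecomposable representation is a string or a band \cite{CB4}. That is, it is $M(\gamma,\mathcal L)$ with $\gamma$ a finite walk or a primitive closed walk, and $\mathcal L$ indecomposable. If it is exact, then at each position $\gamma$ uses exactly one arrow of each line through that position.

Let $\delta$ and $\gamma$ be walks of exact representations, with $\gamma$ closed. Consider the pairs of positions of $\delta$ and $\gamma$ at a common vertex. Join two pairs if both walks pass from the one to the other along the same arrow. The components are circles and intervals, and are called \emph{overlaps}.

At an end of an interval, one walk takes the incoming arrow of a line and the other takes the outgoing arrow. Call the end \emph{good} if $\delta$ takes the outgoing arrow. A \emph{crossing} from $\delta$ to $\gamma$ is an interval with two good ends. Comparing coefficients gives the usual graph map formula \cite{CB1,Kr}:
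\begin{equation}\label{eq:graph}
\Hom(M(\delta,\mathcal L),M(\gamma,\mathcal L'))\cong\bigoplus_{\text{overlaps }c}H^0(c,\mathcal Hom(\mathcal L,\mathcal L')),
\end{equation}
where $c$ runs over the crossings and the circles.

A module of projective dimension at most one is the cone of a map between projectives. So the images under $\Phi$ of all such modules are supported on one finite set of vertices. Let $\wt\Theta$ be the following track. Its branches and switches are the arrows and vertices of $\wt Q$ lying on closed walks over this finite set. The sides of a switch are its two lines, and each side lists the incoming arrow before the outgoing one.

\begin{lemma}\label{lem:noncross}
A finite collection of primitive closed walks on $\wt\Theta$ has no crossings if and only if it is the multicurve $\gamma(\wt w)$ of an integral weight $\wt w$.
\end{lemma}

\begin{proof}
When two parallel strands of $\gamma(\wt w)$ diverge, the one on the left takes the incoming arrow. Left and right are exchanged at the other end of the overlap. So exactly one end is good.

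Conversely, order the positions on each side of a switch lexicographically by their continuations, with incoming before outgoing. If there is no crossing, the orders on the two sides are opposite. Copies of one closed walk can be ordered consistently along that walk, since the surface $N$ is oriented. With these orders the strands are joined as in Definition~\ref{def:track}.
\end{proof}

\begin{construction}\label{cons:X}
Let $\Theta$ be the quotient of $\wt\Theta$ by $\sigma$, modified at each special switch as follows. We keep one side, and we put on the other side the two ends of a new branch.

Integral weights $w$ on $\Theta$ correspond linearly to $\sigma$-invariant integral weights $\wt w$ with an even number of strands at each special switch. For these weights $\sigma$ acts freely on $\gamma(\wt w)$, with quotient $\gamma(w)$. A rank one local system $\nu$ on $\gamma(w)$ pulls back to $\gamma(\wt w)$ and defines an object of $\cT$. We denote the corresponding object of $\per A$ by $X(w,\nu)$.
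\end{construction}

The local systems $\nu$ form a torus, with one coordinate for each component. The rank vector of $\Phi X(w,\nu)$ is an injective linear function of $w$.

\begin{proposition}\label{prop:bricks}
\begin{enumerate}
\item Let $w$ be connected. Then $\End(\Phi X(w,\nu))=\k$ for almost all $\nu$, and each isomorphism class occurs for finitely many $\nu$.
\item Let $B$ be a faithful family of bricks over $A$. There is a unique connected weight $w$ on $\Theta$ such that almost every $B_\lambda$ is isomorphic to some $X(w,\nu)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) There are no crossings, by Lemma~\ref{lem:noncross}. The diagonal circles in \eqref{eq:graph} contribute a one-dimensional space of equivariant maps. Other circles occur only if $\gamma(\wt w)$ consists of two copies of one walk on which $\sigma$ acts by a reflection. Their monodromy is then $\nu^{\pm2}$, so they contribute only for $\nu=\pm1$. The second claim holds because the monodromy of a band is an invariant, up to inversion.

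(2) By Lemma~\ref{lem:pd} and Proposition~\ref{prop:Phi}, almost all $\Phi B_\lambda$ are defined, are pairwise non-isomorphic and have only scalar endomorphisms. Each space in $\Phi B_\lambda$ is a cohomology group of $N\otimes^L_AB_\lambda$ for a fixed complex $N$. Its dimension is therefore constant for almost all $\lambda$. By exactness, so is the rank vector.

By \cite{RR}, the representation of $\wt Q$ underlying $\Phi B_\lambda$ is either indecomposable and $\sigma$-invariant, or of the form $U\oplus\sigma U$ with $U\not\cong\sigma U$ indecomposable. It has two equivariant structures in the first case and one in the second, up to isomorphism. There are finitely many strings of a given dimension vector, and we discard them.

If a band $M(\gamma,\mathcal L)$ is $\sigma$-invariant, then $\sigma$ acts on the circle $\gamma$ by a reflection or a half-turn. A reflection forces the eigenvalue of $\mathcal L$ to be $\pm1$, and we discard these finitely many cases. For a half-turn, the two equivariant structures come from the two local systems on $\gamma/\sigma$ which pull back to $\mathcal L$.

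So almost every $\Phi B_\lambda$ comes from a collection $\wt\gamma$ of one or two closed walks, a free action of $\sigma$ on it with connected quotient, and an indecomposable local system on this quotient. If the local system had rank greater than one, it would give a nonscalar endomorphism. A crossing of $\wt\gamma$ differs from its image under $\sigma$, and the sum of the two graph maps would also be a nonscalar equivariant endomorphism.

Hence the rank is one, and $\wt\gamma=\gamma(\wt w)$ by Lemma~\ref{lem:noncross}. As $\sigma$ acts freely, $\wt w$ has an even number of strands at each special switch. The action is that of Construction~\ref{cons:X}. Indeed, a lift of $\sigma$ is unique unless the two walks are parallel, and in that case both actions exchange them. Finally, $w$ is determined by the rank vector.
\end{proof}

\subsection{The dimension formula}

The next result shows that homomorphisms from a fixed object depend only on bounded pieces of the multicurve. This is where the absence of crossings is essential.

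\begin{proposition}\label{prop:local}
For each $m_0$ there is $m$ with the following property. Let $Y\in\per A$ satisfy $\dim\Phi Y\leq m_0$, and let $i\in\ZZ$. Then, for every integral weight $w$ and general $\nu$, the number $\hom(Y[-i],X(w,\nu))$ is a linear combination of the numbers of occurrences in $\gamma(w)$ of paths of at most $m$ branches. The coefficients depend only on $Y$ and $i$.
\end{proposition}

\begin{proof}
Shifts do not change $\dim\Phi Y$, and $\beta$ is linear in $w$. So by \eqref{eq:hom} it suffices to treat $\hom(\Phi Y,\Phi X(w,\nu))$.

The homomorphisms between the underlying representations of $\wt Q$ split into invariant and anti-invariant ones. Changing the equivariant structure of $\Phi X(w,\nu)$ by a sign only changes signs in $\nu$. So for general $\nu$ the two parts have equal dimension, and we may work over $\wt Q$.

For general $\nu$ the circles in \eqref{eq:graph} contribute nothing. It remains to count the crossings from $\delta$ to $\gamma(\wt w)$, where $\delta$ is a string or band with $u\leq2m_0$ positions. Those with at most $u$ positions are counted by occurrences of walks of at most $u+1$ arrows.

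An overlap with more than $u$ positions can occur only if $\delta$ is closed. We claim that if such an interval has one good end, then it has two. Let $p_1,\dots,p_l$ be its positions on $\gamma(\wt w)$, with $l>u$. The pairs $(p_j,p_{j+u})$, $1\leq j\leq l-u$, form an overlap of $\gamma(\wt w)$ with itself. At its first end $p_{1+u}$ follows $\delta$ and $p_1$ does not. At its last end $p_{l-u}$ follows $\delta$ and $p_l$ does not. Suppose that the end at $p_1$ is good and the end at $p_l$ is not. Then $p_1$ and $p_{l-u}$ both take incoming arrows. This is a crossing of $\gamma(\wt w)$ with itself, contrary to Lemma~\ref{lem:noncross}.

So, after orienting $\delta$, the long crossings are counted by their initial ends. Such an end is an incoming arrow followed by $u$ arrows of $\delta$, starting at a position where $\delta$ has an outgoing arrow behind it. These are again occurrences of walks of $u+1$ arrows. A walk of bounded length in $\wt\Theta$ projects to a path of bounded length in $\Theta$, and the proposition follows.
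\end{proof}

\section{Families of bricks via train tracks}

\subsection{The model}

\begin{theorem}\label{thm:model}
Theorem~\ref{thm:A} holds.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:g}(4), only finitely many annihilators occur. Passing to the quotients, it suffices to find tracks for the faithful families over a tame algebra $A$ which has one. We distinguish the cases of Proposition~\ref{prop:types}.

\emph{Case} (I). Here $A$ is the endomorphism algebra of a tilting bundle on a domestic or tubular line $\XX$. The classes in $K_0(\XX)$ fixed by $\tau$ form a lattice $\mathcal R$ of rank one or two. By the classification of sheaves \cite{GL,LM}, a class $x$ contains infinitely many bricks of $D^b(\coh\XX)$, counted up to even shifts, if and only if $x$ is a primitive element of $\mathcal R$. Almost all of these bricks are then the quasi-simple objects in the homogeneous tubes of one tubular family.

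Let $T$ be an indecomposable summand of the tilting bundle. For almost all sheaves $E$ in such a family, one of $\Hom(T,E)$ and $\Ext^1(T,E)$ vanishes. So these bricks give $A$-modules exactly when the dimension vector of $x$ is nonnegative.

By Lemma~\ref{lem:g}(3), the families of bricks over $A$ thus correspond to the primitive vectors of $\mathcal R$ with nonnegative dimension vector. By Lemma~\ref{lem:g}(4), the faithful ones correspond to the primitive vectors in a finite disjoint union of rational rays and open rational sectors. Subdivide the sectors into unimodular ones. A ray is accounted for by a circle. An open unimodular sector is accounted for by the track with one switch and sides $(b_1,b_2)$, $(b_1,b_2)$. This track exchanges two intervals, so its connected positive weights are the coprime pairs. The dimension vector and the $g$-vector are injective linear functions of $x$, as required.

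\emph{Cases} (II) \emph{and} (III). Consider the following objects of $\per A$:
\begin{itemize}
\item the indecomposable projective modules;
\item for each $a\in A$, the cone of right multiplication by $a$ on $A$;
\item for each simple right module $U$, the $A$-dual of the first three terms of a projective resolution of $U$.
\end{itemize}
Their images under $\Phi$ have bounded dimension. Maps from their shifts to an object $X$ compute the dimension vectors of the cohomology of $X$. If $X$ is a module, they also compute the rank of each $a$ on $X$, and $\Tor_i(U,X)$ for $i=0,1$. The latter give the terms of the minimal presentation of $X$.

Take $m$ as in Proposition~\ref{prop:local}, and split $\Theta$ into tracks $\Theta_j$ by Lemma~\ref{lem:split}. We identify the weights on $\Theta_j$ with their images. On each $\Theta_j$, the dimensions of all these spaces of maps to $X(w,\nu)$, for general $\nu$, are linear functions of $w$.

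We use repeatedly the following remark. A linear function which is nonnegative on the positive integral weights of $\Theta_j$, and vanishes at one of them, is zero. We now select tracks in three steps.

First, $\sum_{i\neq0}\dim H^i(X(w,\nu))$ is linear in $w$ and nonnegative. So the general $X(w,\nu)$ is a module either for all integral weights on $\Theta_j$, or for no positive one. Keep the tracks of the first kind. On them the dimension vector and the $g$-vector are linear in $w$. The dimension is positive on nonzero integral weights, hence on all nonzero weights.

Second, the rank of $a\in A$ on $X(w,\nu)$ is linear in $w$ and nonnegative. So the set of $a$ which kill the general $X(w,\nu)$ is the same for all positive $w$. Keep the tracks for which this set is zero.

Third, let $X=X(w,\nu)$ and $X'=X(w',\nu')$ be modules. Then $\Hom(X[1],X')=0$, and $\Phi$ is full. So Proposition~\ref{prop:Phi} gives $\beta(w,w')=\varepsilon(X,X')\geq0$. Apply the remark to each variable in turn. It shows that either $\beta$ vanishes identically on $W(\Theta_j)$, or $\beta(w,w)>0$ for all positive $w$. For connected $w$ and almost all $\nu$, Proposition~\ref{prop:bricks}(1) gives
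$$\dim\End X(w,\nu)=1+\beta(w,w).$$
Keep the tracks on which $\beta$ vanishes.

Let $w\in\Conn(\Theta_j)$ for a track that we have kept. Almost all $X(w,\nu)$ are bricks with the same dimension vector and $g$-vector, and they form infinitely many isomorphism classes. By Theorem~\ref{thm:CB} and Lemma~\ref{lem:g}(3), almost all of them belong to a single family $B(w)$. This family is faithful by the second step.

Conversely, let $B$ be a faithful family, and let $w$ be the weight given by Proposition~\ref{prop:bricks}(2). It is a positive weight on exactly one $\Theta_j$. Infinitely many of the $X(w,\nu)$ are members of $B$, so $\Theta_j$ passes all three steps, and $B=B(w)$. The uniqueness in Proposition~\ref{prop:bricks}(2) shows that $w\mapsto B(w)$ is injective.
\end{proof}

\subsection{The growth of the number of families}

\begin{theorem}\label{thm:count}
Theorem~\ref{thm:B} holds.
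\end{theorem}

\begin{proof}
On each track of Theorem~\ref{thm:A}, the function $w\mapsto\|\dv B(w)\|$ extends to a seminorm which is positive on nonzero weights. Apply Proposition~\ref{prop:count} and add the contributions. The limit exists and is positive, with $d\geq2$ the largest exponent that occurs.

It remains to bound $d$. Choose a track with exponent $d$, and replace $A$ by $A/I_j$. By Proposition~\ref{prop:count}, the connected weights have positive density in an open part of a rational subspace $V$ of dimension $d$. By Lemma~\ref{lem:g}(3), the linear map $g$ is injective on connected weights. If it had a kernel on $V$, it would take only $O(L^{d-1})$ integral values on the weights of size at most $L$ in $V$. So $g$ is injective on $V$, and $d\leq n$.

Suppose that $d=n$. Then the rays through the $g$-vectors of families are dense in an open cone. By Lemma~\ref{lem:g}(1),(2) and \eqref{eq:g}, a general member of a family is semistable for its own $g$-vector. But no nonzero module is semistable in the interior of the cone of a support $\tau$-tilting pair \cite{BST}, and these cones are dense for a tame algebra \cite{PY}. This contradiction gives $d\leq n-1$.
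\end{proof}

\section{An example}

Let $A_n$ be the gentle algebra studied in \cite{DLPPRT}. Its quiver has vertices $1,\dots,n$ and arrows $\alpha_i,\beta_i:i\to i+1$, and its relations are $\alpha_{i+1}\beta_i=0=\beta_{i+1}\alpha_i$. The arrows form two lines, $\alpha_1,\beta_2,\alpha_3,\dots$ and $\beta_1,\alpha_2,\beta_3,\dots$. So \eqref{eq:graph} and Lemma~\ref{lem:noncross} apply directly. The families of bricks are the connected integral weights on the resulting track, where we now allow zero entries.

The switch conditions say that $\alpha_i$ and $\beta_i$ have the same weight $r_i$. The corresponding dimension vector is
$$(r_1,\ r_1+r_2,\ \dots,\ r_{n-2}+r_{n-1},\ r_{n-1}).$$
Suppose that $r_1>\dots>r_{n-1}>r_n=0$. Of the strands leaving the vertex $1$ along $\alpha_1$, exactly $r_i-r_{i+1}$ turn back at the vertex $i+1$. These blocks leave in the order $1,\dots,n-1$ and return along $\beta_1$ in the opposite order. The first return map is thus the interval exchange with lengths $r_i-r_{i+1}$ and the order-reversing permutation. This permutation is irreducible for $n\geq3$. By Lemma~\ref{lem:density}, the exponent of $A_n$ is $d=n-1$, so the bound in Theorem~\ref{thm:B} is sharp.

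For $n=3$, the weight $(r_1,r_2)$ is connected if and only if $r_1$ and $r_2$ are coprime. The number of families of bricks of dimension at most $L$ is therefore asymptotic to
$$\frac{6}{\pi^2}\cdot\frac12\Big(\frac L2\Big)^2=\frac{3}{4\pi^2}\,L^2.$$

For $n=5$, the permutation belongs to the stratum $\cH(2)$ of abelian differentials of genus two, where $P_1=4/9$ \cite{Z1}. Hence, among the integral vectors with $r_1>r_2>r_3>r_4>0$, those which give the dimension vector of a family of bricks over $A_5$ have density
$$\frac{4}{9\,\zeta(4)}=\frac{40}{\pi^4}.$$

\end{document}
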